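\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\title{The irreducibility of the non-ordinary locus\\ in families with big monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a Bertini theorem for the Hasse invariant. Consider any family of smooth projective varieties in characteristic zero with big monodromy and at least two moduli. For almost all $p$, the non-ordinary locus of its reduction modulo $p$ is reduced and irreducible, away from a fixed finite set of divisors with smaller monodromy. This locus stays irreducible in every connected tame cover, so it has the same $\ZZ_\ell$ monodromy as the whole family. In particular, in genus at least four the non-ordinary Prym varieties form an irreducible divisor for all large $p$.

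\noindent{\bf keywords} Hasse invariant, $p$-rank, monodromy, Ax--Schanuel, Prym variety
\end{abstract}

\section{Introduction}

Let $f:Y\to X$ be a smooth projective family over a smooth irreducible base of characteristic $p$. Frobenius acts on $R^wf_*\cO_Y$. When this sheaf is locally free, the determinant of the action is the Hasse invariant $\Ha$, and we call its zero scheme the \emph{non-ordinary locus}. For curves or abelian varieties, with $w=1$, this is the locus where the $p$-rank drops. For the Legendre family it consists of $(p-1)/2$ reduced points \cite{igusa}. Over a base of higher dimension it is typically a divisor whose degree grows with $p$, and a basic problem is to determine its irreducible components.

In this paper we solve this problem, in large characteristic, for all families with big monodromy and at least two moduli. Big monodromy means that the connected algebraic monodromy group of the primitive cohomology is the full symplectic or special orthogonal group. The number of moduli is the rank of the Kodaira--Spencer map of $f_*\Omega^w_{Y/X}$. When $w$ is even, we always assume that the primitive Betti number is at least $2h^{w,0}+3$. The letter $s$ stands for a reduction to positive characteristic. For a family over a number field, ``almost all $s$'' excludes finitely many primes; see Section \ref{Sfam}.

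\paragraph{Theorem \ref{Tmain}}
{\it Let $f:Y\to X$ be a family over $\CC$ with big monodromy and at least two moduli. There are finitely many irreducible divisors in $X$, none with big monodromy, whose complement $U$ has the following properties for almost all $s$.
\begin{enumerate}
\item[(a)] The zero scheme $Z_s$ of $\Ha$ in $U_s$ is a nonempty, reduced and irreducible divisor.
\item[(b)] The preimage of $Z_s$ in every connected tame finite \'etale cover of $X_s$ is irreducible.
\end{enumerate}}

It follows that $Z_s$ and $X_s$ have the same $\ZZ/\ell$ and $\ZZ_\ell$ monodromy for every $\ell\ne p$ (Corollary \ref{Cmono}). Neither hypothesis can be omitted, and the exceptional divisors do occur (Remark \ref{Rsharp}).

For the full moduli space $\mathcal A_g$ with $g\ge2$, the non-ordinary locus is irreducible by work of Chai \cite{chai} and of Ekedahl and van der Geer \cite{evdg}. Their methods use Hecke correspondences or the smallest Ekedahl--Oort strata, and neither is available on a general subvariety.

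For moduli spaces of curves the usual tool is degeneration to stable curves. In this way Faber and van der Geer \cite{fvdg} compute the dimensions of the $p$-rank strata of $\mathcal M_g$, and Achter and Pries \cite{ap} compute the monodromy of each component. Ozman and Pries \cite{op} show that almost ordinary Prym varieties occur in codimension one. These arguments do not determine the number of components, a difficulty pointed out in \cite[Section 1]{op}. See also \cite{lw} for the monodromy of divisors in $\mathcal M_g$. We know of no earlier irreducibility theorem that applies to an arbitrary family.

As applications, we treat subvarieties of $\mathcal A_g$ and the moduli space $\mathcal R_g$ of connected \'etale double covers of curves of genus $g$.

\paragraph{Corollary \ref{Cag}}
{\it Theorem \ref{Tmain} applies to every smooth Hodge generic subvariety $X\subset\mathcal A_{g,n}$, $n\ge3$, of dimension at least two. If $X$ has codimension at most $g-3$, then $U=X$.}

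\paragraph{Corollary \ref{Cprym}}
{\it Let $g\ge4$. For all but finitely many $p$, the covers with non-ordinary Prym variety form a reduced and irreducible divisor in $\mathcal R_g\otimes\overline{\mathbb F}_p$.}

\medskip

The proof reduces to a surface. There we show that each non-exceptional component of the non-ordinary locus has larger intersection number with itself than with the rest of the locus. The Hodge index theorem then leaves room for only one such component. The use of this argument in covers goes back to Nori \cite{nori}.

The main task is therefore to bound the singularities of the locus. As in Igusa's work, we use the fact that $\Ha$ satisfies a system of differential equations which does not depend on $p$ \cite{katz72}. The Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn} constrains the solutions of this system. The constraints involve only finitely many derivatives, so they survive reduction modulo $p$; Urbanik \cite{urbanik} uses jets in a similar way for loci of algebraic cycles. We then count singular points with an auxiliary polynomial, in the manner of Stepanov \cite{stepanov} and Heath-Brown \cite{hb}.

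The method gives no explicit bound for the excluded primes, and we do not treat strata of higher codimension.

\section{Hasse invariants and horizontal sections}

\subsection{Families and their reductions}\label{Sfam}

Let $X$ be a smooth irreducible quasi-projective complex variety. Let $f:Y\to X$ be smooth and projective, with connected fibers of dimension $d$ and a relatively ample class $\alpha$. Fix $1\le w\le d$.

Let $H$ be the primitive part of $H^w_{\rm dR}(Y/X)$, and let $N$ be its rank. It carries the Gauss--Manin connection and a horizontal perfect pairing $\langle\cdot,\cdot\rangle$ of sign $\epsilon=(-1)^w$. The subbundle $E=f_*\Omega^w_{Y/X}$ is isotropic, and $R^wf_*\cO_Y=H/E^\perp=E^\vee$. Put $r=\operatorname{rank}E$ and $\lambda=\det E$. If $w$ is odd, let $G={\rm Sp}_N$. If $w$ is even, let $G={\rm SO}_N$ and \emph{assume that $N\ge2r+3$}.

\begin{definition}
The family has \emph{big monodromy} if the identity component of the Zariski closure of the monodromy group of $H$ is $G$. An irreducible subvariety of $X$ has big monodromy if the restriction of $f$ to its smooth locus does. The family has \emph{at least two moduli} if the Kodaira--Spencer map $T_X\to{\rm Hom}(E,H/E)$ has generic rank at least two.
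\end{definition}

Until Section \ref{Sapp} we assume that both conditions hold. Then $r\ge1$, $N\ge4$, and $G$ is almost simple.

These data have a model over a finitely generated subring $R\subset\CC$. We enlarge $R$ whenever finitely many further objects need a model. A statement holds for \emph{almost all $s$} if it holds for all geometric points $s:\Spec k\to\Spec R$ of positive characteristic in some dense open subset. Here $k$ is any algebraically closed field, and $p$ denotes its characteristic. By Chevalley's theorem, enlarging $R$ does not change this notion. In particular, we may assume that $p$ exceeds any given constant. A \emph{constant} never depends on $s$.

Write $\Fr$ for the absolute Frobenius of $X_s$. The Hasse--Witt map is a linear map $\Fr^*E^\vee\to E^\vee$. Its determinant is $\Ha\in H^0(X_s,\lambda^{p-1})$.

For almost all $s$, the variety $X_s$ has a normal crossings compactification. A finite \'etale cover is \emph{tame} if it is tamely ramified along the boundary. This property is independent of the compactification and is stable under pullback \cite[Thm.\ 1.1]{ks}.

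\subsection{Isotropic Grassmannians}

Let $\Phi\to X$ be the bundle of isotropic $r$-planes in $H$, embedded in the bundle of lines in $\bigwedge^rH$. Locally on $X$, choose linear coordinates $v=(v_a)$ on $\bigwedge^rH$. Pairing with a local generator of $\lambda\subset\bigwedge^rH$ defines a linear form $h\in\cO_X[v]$. Let $\Theta\subset\Phi$ be the zero scheme of $h$. It parametrizes the planes whose pairing with $E$ is degenerate.

\begin{lemma}\label{Lgrass}
For $z\in X(\CC)$, the fiber $\Phi_z$ is homogeneous under $G$ and has dimension $\nu\ge3$. The divisor $\Theta_z$ is integral, and its singular locus has codimension at least three in $\Phi_z$.
\end{lemma}

\begin{proof}
Homogeneity is Witt's theorem. The dimension is $\nu=\nu(N,r)=r(N-r)-r(r+\epsilon)/2$, which is at least three.

Suppose that the pairing of $D\in\Theta_z$ with $E$ has corank one, and that its kernels are spanned by $a\in D$ and $e\in E$. The derivative of $h$ in the direction $u\in{\rm Lie}(G)$ is a nonzero multiple of $\langle ua,e\rangle$. This vanishes for all $u$ only if $\epsilon=1$ and $a$ is proportional to $e$. For $\epsilon=1$, the planes with $D\cap E\ne0$ form a set of dimension at most $r-1+\nu(N-2,r-1)$. Its codimension is at least $N-2r\ge3$.

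If the corank is at least two, then $D\subset E_0^\perp$ for a two-dimensional $E_0\subset E$. Let $j=\dim D\cap E_0$. Choose successively $E_0$, the subspace $D\cap E_0$, the image of $D$ in $E_0^\perp/E_0$, and $D$. This gives at most
\[
2(r-2)+j(2-j)+\nu(N-4,r-j)+(r-j)(2-j)
\]
parameters. For $j=0,1,2$ the codimension is therefore at least
\[
4,\qquad N-2r+(3-\epsilon)/2,\qquad 2(N-2r)+2-\epsilon,
\]
respectively. The case $j=1$ occurs only if $N-2r\ge2$. So the codimension is always at least three.

Thus $\Theta_z$ is normal by Serre's criterion. It is connected because it is ample, and so it is integral.
\end{proof}

The connection lifts each vector field $\partial$ on $X$ to a derivation of the graded ring $\cO_X[v]$, again written $\partial$. This derivation preserves the ideal of $\Phi$. For every horizontal section $\sigma$ of $\bigwedge^rH$ and every $P\in\cO_X[v]$, it satisfies
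\begin{equation}\label{Echain}
\partial\bigl(P(\sigma)\bigr)=(\partial P)(\sigma).
\end{equation}
This identity also holds on $X_s$. Over $\CC$, the graphs of the flat families of planes are the \emph{leaves} of a foliation of $\Phi$.

\subsection{The conjugate section}

\begin{lemma}\label{Lconj}
For almost all $s$ there is a nowhere vanishing horizontal map
\[
\sigma:\lambda^{-p}=\Fr^*\lambda^{-1}\longrightarrow\textstyle\bigwedge^rH
\]
on $X_s$ which defines a section of $\Phi_s$ and satisfies $h(\sigma)=\Ha$.
\end{lemma}

\begin{proof}
For almost all $s$, the Hodge and de Rham cohomology sheaves are locally free and commute with base change, and the Hodge spectral sequence degenerates. The conjugate spectral sequence then degenerates as well \cite[2.3.2]{katz72}. It gives an increasing, multiplicative filtration $C_\bullet$ of $H^m_{\rm dR}$ by horizontal subbundles. The graded pieces are the bundles $\Fr^*R^{m-j}f_*\Omega^j$ with their canonical connections. In particular, $C_jH^m=0$ when $m-j>d$.

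Let $D=C_0H^w=\Fr^*E^\vee$. The composite $D\to H^w_{\rm dR}\to E^\vee$ is the Hasse--Witt map \cite[2.3.4]{katz72}. Since $\alpha\in C_1H^2$, we have
\[
\alpha^{d-w+1}D\subset C_{d-w+1}H^{2d-w+2}=0,\qquad \alpha^{d-w}D\cdot D\subset C_{d-w}H^{2d}=0.
\]
So $D$ is primitive and isotropic. Let $\sigma$ be the $r$th exterior power of $D\to H$.
\end{proof}

A local generator of $\lambda$ gives a horizontal generator of $\lambda^{-p}$. We use it to regard $\sigma$ locally as a horizontal section of $\bigwedge^rH$.

\subsection{Degeneration}

\begin{definition}
The family is \emph{prepared} if $X=S-B_0$ for a smooth projective surface $S$ and a simple normal crossings divisor $B_0$, the local monodromy of $H$ along $B_0$ is unipotent, and the Zariski closure of the monodromy group is $G$.
\end{definition}

For a prepared family, we also write $H$ for Deligne's canonical extension to $S$. The pairing extends, and $E$ extends to a subbundle \cite{schmid}. Thus $\lambda$ is a line bundle on $S$. Because the local monodromy is unipotent, these extensions commute with pullback.

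\begin{lemma}\label{Lext}
Suppose that the family is prepared. Then $\lambda$ is big. For almost all $s$, the map $\sigma$ extends to a nowhere vanishing map $\lambda^{-p}\to\bigwedge^rH$ on $S_s$.
\end{lemma}

\begin{proof}
The curvature of the Hodge metric on $\lambda$ is semipositive, and it is positive where the Kodaira--Spencer map is injective \cite{griffiths}. This form computes the intersection numbers of $\lambda$ on $S$ \cite[Section 5]{kollar}. So $\lambda^2>0$ and $\lambda$ has nonnegative degree on an ample curve. Hence $\lambda$ is big.

Let $B_i$ be a component of $B_0$, and apply semistable reduction \cite{kkms} at its generic point. We obtain a smooth surface $S'$ and a quasi-finite map $S'\to S$ whose image meets $B_i$, such that the pullback of $Y$ extends to a semistable family over $S'$. The logarithmic de Rham cohomology of this family is the canonical extension. Its Hodge sheaves are locally free, and its Hodge spectral sequence degenerates \cite{steenbrink}. These properties persist for almost all $s$.

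By the logarithmic Cartier isomorphism \cite[Sections 1--2]{illusie} and a comparison of ranks, the conjugate spectral sequence on $S'_s$ degenerates. Hence $\Fr^*E^\vee\to H$ is the inclusion of a subbundle on $S'_s$. Since $S'\to S$ is flat, $\sigma$ is regular and nowhere zero on the image of $S'_s$.

It follows that $\sigma$ is regular on $S_s$, and that it is nonzero outside the reduction of a fixed finite subset of $B_0$. Let $z$ be a point of that subset. Apply the same argument to the exceptional curve of the blowup at $z$. The pullback of $\sigma$ does not vanish identically on this curve, so $\sigma(z)\ne0$.
\end{proof}

\section{Irreducibility}

In Sections \ref{Shor}--\ref{Ssurf} the family is prepared.

\subsection{Horizontal curves}\label{Shor}

We use the following two results.

\begin{description}
\item[Ax--Schanuel] (\cite[Thm.\ A]{bcfn}; see also \cite[Section 3.1]{bt}). Let $\mathcal P\to X$ be an algebraic $G$-torsor with a flat connection and Zariski dense monodromy, where $G$ is semisimple. Let $V\subset\mathcal P$ be an algebraic subvariety, and let $\Gamma$ be an irreducible analytic germ contained both in $V$ and in a leaf. If $\dim V<\dim\Gamma+\dim G$, then the Zariski closure of the image of $\Gamma$ in $X$ has algebraic monodromy group of dimension less than $\dim G$.
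\item[Normality] (\cite[Thm.\ 1]{andre}). For a polarized integral variation of Hodge structure on a smooth variety, the connected algebraic monodromy group is a normal subgroup of the Mumford--Tate group at any Hodge generic point.
\end{description}

We also use the Nullstellensatz for countably generated $\CC$-algebras, which holds because $\CC$ is uncountable.

Let $W\subset S$ be an affine open set with \'etale coordinates $x,y$, over which $H$ and $\lambda$ are trivial. Put
\[
\mathcal J=\cO(W)[v,x_1,y_1,x_2,y_2,\dots],\qquad
\delta=x_1\partial_x+y_1\partial_y+\sum_{j\ge1}\Bigl(x_{j+1}\frac{\partial}{\partial x_j}+y_{j+1}\frac{\partial}{\partial y_j}\Bigr).
\]
The derivation $\delta$ is defined over $W\cap X$. A complex point of $\Spec\mathcal J$ over $X$ determines a formal arc in $X$, with derivatives $x_j,y_j$, together with a horizontal section of $\bigwedge^rH$ along that arc. A polynomial $P$ in $v$ vanishes on this section exactly when all $\delta^jP$ vanish at the point. The arc is \emph{immersed} if $(x_1,y_1)\ne0$.

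\begin{lemma}\label{Las}
Let $\Lambda\subset\Phi$ be a closed subset whose generic fiber has codimension at least two. There is a dense open $U\subset X$ such that no immersed formal arc in $U$ has a horizontal lift contained in $\Lambda$.
\end{lemma}

\begin{proof}
Choose $W\subset X$ over which $\Lambda$ has codimension at least two. Let $P_1,\dots,P_m$ be homogeneous equations for $\Lambda$ in the ambient projective space. Consider the conditions
\[
v\ne0,\qquad(x_1,y_1)\ne0,\qquad\delta^jP_i=0\quad(1\le i\le m,\ 0\le j\le n).
\]
They are solvable over a constructible set $W_n\subset W$. It suffices to show that some $W_n$ is not dense.

Suppose that all $W_n$ are dense. By Baire's theorem there is a Hodge generic point $z\in\bigcap W_n$ at which the Kodaira--Spencer map is injective. By the Nullstellensatz, the conditions for all $n$ have a common solution over $z$. So some leaf meets $\Lambda$ in an analytic germ over $z$ which contains a nonconstant formal arc. This germ has positive dimension, and so it contains a germ of a curve.

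Lift this curve to a leaf of the $G$-torsor $\mathcal P$ of frames of $H$. The preimage of $\Lambda|_W$ in $\mathcal P$ has dimension at most $\dim G$. By Ax--Schanuel, the projection of the curve lies in an irreducible algebraic curve $C\ni z$ whose connected algebraic monodromy group $G_C$ is smaller than $G$.

The point $z$ is Hodge generic for both $X$ and $C$. The Mumford--Tate group at $z$ therefore contains $G$ and normalizes $G_C$. As $G$ is almost simple, $G_C$ is trivial. By the theorem of the fixed part \cite[7.22]{schmid}, the Hodge filtration is flat along $C$. This contradicts the injectivity of the Kodaira--Spencer map near $z$.
\end{proof}

We now pass to characteristic $p$, in a form that also controls the boundary. For an arc $\gamma:\Spec k[[\tau]]\to W_s$, write $\ord_\gamma$ for the order in $\tau$ of a pullback along $\gamma$. Put
\[
\rho(\gamma)=\min\bigl(\ord(dx/d\tau),\ \ord(dy/d\tau)\bigr).
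\]

\begin{lemma}\label{Larc}
Let $\Lambda$ and $U$ be as in Lemma \ref{Las}, and let $B$ be an effective divisor containing $S-U$. Suppose that $B\cap W$ has equation $t$. Let $P_1,\dots,P_m\in\cO(W)[1/t][v]$ be homogeneous polynomials which cut out the set $\Lambda$ in $\Phi$ over $W-B$. There is a constant $c$ such that, for almost all $s$ and every arc $\gamma$ in $W_s$ not contained in $B_s$,
\begin{equation}\label{Earc}
\min_i\ord_\gamma P_i(\sigma)\le c\,\bigl(1+\ord_\gamma t+\rho(\gamma)\bigr).
\end{equation}
In particular, for almost all $s$, the section $\sigma$ maps no curve of $S_s-B_s$ into $\Lambda_s$.
\end{lemma}

\begin{proof}
Let $u$ be $x_1$ or $y_1$, and let $v_a$ be a coordinate. By Lemma \ref{Las}, $v_au$ vanishes at every complex point of $\Spec\mathcal J[1/t]$ at which the equations of $\Phi$ and all $\delta^jP_i$ vanish. Apply the Nullstellensatz and clear denominators. Modulo the ideal of $\Phi$, we obtain identities
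\[
(t\,v_a\,u)^M=\sum_{i}\sum_{j\le n}Q_{ij}\,\delta^jP_i,\qquad Q_{ij}\in\mathcal J.
\]
There are finitely many pairs $(a,u)$. So we may use the same $M$ and $n$ for all of them, and the identities hold for almost all $s$.

Substitute $\sigma\circ\gamma$ for $v$, and substitute the $j$th derivatives of $x\circ\gamma$ and $y\circ\gamma$ for $x_j$ and $y_j$. By Lemma \ref{Lext}, each $Q_{ij}$ becomes an element of $k[[\tau]]$, and some $v_a$ becomes a unit. By \eqref{Echain}, $\delta^jP_i$ becomes the $j$th derivative of $P_i(\sigma)\circ\gamma$. Choose $u$ of order $\rho(\gamma)$. Comparing orders gives
\[
M\bigl(\ord_\gamma t+\rho(\gamma)\bigr)\ge\min_i\ord_\gamma P_i(\sigma)-n.
\]
This proves \eqref{Earc}. For the last assertion, cover $S$ by finitely many sets $W$ and let $\gamma$ parametrize the curve at a smooth point.
\end{proof}

Let $\Sigma\subset\Theta$ be the closed set defined locally by $h=\partial_xh=\partial_yh=0$. By \eqref{Echain}, a point $z\in X_s$ is a singular point of the non-ordinary locus exactly when $\sigma(z)\in\Sigma_s$.

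\begin{lemma}\label{Lsigma}
The generic fiber of $\Sigma$ has codimension at least three in the generic fiber of $\Phi$.
\end{lemma}

\begin{proof}
Otherwise $\Sigma$ contains an irreducible subvariety $\Lambda$ which dominates $X$ and has codimension exactly two in $\Phi$. Then $\dim\Lambda=\nu$. By Lemma \ref{Lgrass}, a general point of $\Lambda$ lies in the smooth locus $\Theta^\circ$ of $\Theta$.

Let $U$ be as in Lemma \ref{Las}. Over a small ball $\Delta\subset U$, the connection identifies $\Phi$ with $\Delta\times\Phi_z$. Let $q$ be the second projection. The critical locus of $q|_{\Theta^\circ}$ is $\Sigma\cap\Theta^\circ$, so $q(\Lambda\cap\Theta^\circ)$ has measure zero by Sard's theorem. Hence $q|_\Lambda$ has rank less than $\nu$ at a general point, and its fiber through that point contains a smooth curve. This curve is horizontal, contrary to the choice of $U$.
\end{proof}

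\subsection{Singularities of the non-ordinary locus}

Fix an ample divisor $L$ on $S$. Since $\lambda$ is big, some divisor $n\lambda-L$ with $n>0$ is linearly equivalent to an effective divisor. Fix a reduced divisor $B$ which contains the support of this effective divisor, and whose complement lies in an open set given by Lemma \ref{Las} for $\Sigma$. In particular $B\supset B_0$. Every irreducible curve $A\subset S_s$ not contained in $B_s$ satisfies $0<L\cdot A\le n\lambda\cdot A$. So for each fixed divisor $B'$ on $S$ there is a constant $c(B')$ such that, for almost all $s$ and all such $A$,
\begin{equation}\label{Edeg}
A\cdot B'\le c(B')\,\lambda\cdot A.
\end{equation}

Cover $S$ by finitely many sets $W$ on which $B$ has an equation $t$. On $W_s$, the extension of $\Ha$ is the regular function $\varphi=h(\sigma)$. Write $\varphi_x,\varphi_y$ for its partial derivatives, and let $Z\subset S_s$ be its zero scheme.

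A \emph{branch} of a curve $A$ is the arc at a point of its normalization. For an irreducible curve $A\subset Z$ and a branch $\gamma$ of $A$, put
\[
m(\gamma)=\min(\ord_\gamma\varphi_x,\ \ord_\gamma\varphi_y),\qquad m(A)=\sum_\gamma m(\gamma).
\]
These numbers do not depend on the charts.

\begin{lemma}\label{Lmult}
There are constants $\mu$ and $c_1$ with the following properties for almost all $s$. The scheme $Z$ is a divisor of class $(p-1)\lambda$, and it has multiplicity at most $\mu$ at every point. Every component $A\not\subset B_s$ of $Z$ has multiplicity one in $Z$, and
\begin{equation}\label{Em}
m(A)\le c_1\mu\,\#(A\cap\Sing Z)+c_1\,A\cdot B.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{Larc} to $h,\partial_xh,\partial_yh$. It gives
\[
\min(\ord_\gamma\varphi,\ \ord_\gamma\varphi_x,\ \ord_\gamma\varphi_y)\le c\,(1+\ord_\gamma t+\rho(\gamma)).
\]
First let $\gamma$ be a general line, in the coordinates $x,y$, through a point $z$. Then $\rho(\gamma)=0$, and $\ord_\gamma t$ is the multiplicity of $B_s$ at $z$, which is bounded. So the multiplicity of $\varphi$ at $z$ is bounded by a constant $\mu$. In particular $\varphi\ne0$.

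Now let $\gamma$ be a branch of $A$. Its multiplicity is at most $\mu$, and we may assume that $\mu<p$. Hence $\rho(\gamma)<\mu$. Since $\varphi$ vanishes on $\gamma$, we get $m(\gamma)\le c_1(1+\ord_\gamma t)$ for a constant $c_1$. In particular $m(\gamma)$ is finite, so $A$ has multiplicity one.

Finally, $m(\gamma)=0$ unless $\gamma$ is centered at a singular point of $Z$, and there are at most $\mu$ branches at each point. Summing over the branches gives \eqref{Em}.
\end{proof}

A curve of degree proportional to $p$ can have on the order of $p^2$ singular points. To obtain a better bound we construct an auxiliary polynomial.

Let $K=\CC(S)$, and fix the coordinates $x,y$ of one chart. Let $\mathcal H_n=H^0(\Phi_K,\cO(n))$. By the Borel--Weil theorem, every element of $\mathcal H_n$ is the restriction of a form of degree $n$ in $v$. The derivations $\partial_x$ and $\partial_y$ act on $\mathcal H_n$ and commute.

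\begin{lemma}\label{Laux}
Let $\kappa\ge1$ be an integer. There are integers $b\ge0$ and $T\ge\max(1,\kappa b)$, and an element $P\in\mathcal H_b$, with the following properties. The element $P$ does not vanish on $\Theta_K$, and $\partial_x^i\partial_y^jP$ vanishes on $\Sigma_K$ whenever $i+j<T$.
\end{lemma}

\begin{proof}
For a component $\Sigma'$ of $\Sigma_K$, let $o_{\Sigma'}(P)$ be the least $i+j$ such that $\partial_x^i\partial_y^jP$ does not vanish on $\Sigma'$. This is the order of the Taylor series of $P$, whose coefficients lie in the homogeneous coordinate ring of $\Sigma'$. That ring is a domain, so $o_{\Sigma'}$ is additive on products. Moreover $o_{\Sigma'}(h)$ is finite, since otherwise $\Sigma$ would contain a germ of a leaf over $S-B$. Let $\mu_0$ be an integer which bounds these finitely many numbers.

Given $n\ge1$, consider the conditions that $Q\in\mathcal H_n$ satisfy $o_{\Sigma'}(Q)\ge(\kappa+\mu_0)n$ for all $\Sigma'$. In terms of $K$-bases, they form a homogeneous linear system of partial differential equations over $K$. The number $n_1$ of unknown functions is $\dim_K\mathcal H_n$, which grows like $n^\nu$. There are $O(n^2)$ derivatives to consider. By Lemma \ref{Lsigma}, each has its restriction to $\Sigma_K$ in a space of dimension $O(n^{\nu-3})$. So the number $n_2$ of equations is $O(n^{\nu-1})$. Fix $n$ with $n_1>n_2$.

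This system has a nonzero solution over $K$. To see this, let $L'$ be an effective ample divisor containing the poles of its coefficients and of $\partial_x,\partial_y$. For some $a_0$ and all $a\ge0$, the system defines a $\CC$-linear map
\[
H^0(S,\cO(aL'))^{n_1}\longrightarrow H^0(S,\cO((a+a_0)L'))^{n_2}.
\]
By Riemann--Roch, the source is larger than the target when $a$ is large.

Write a nonzero solution as $Q=h^jP$, with $j\le n$ maximal and $P\in\mathcal H_{n-j}$. Since $\Theta_K$ is integral, $P$ does not vanish on it. Also $o_{\Sigma'}(P)\ge(\kappa+\mu_0)n-\mu_0j\ge\kappa n$. Take $b=n-j$ and $T=\kappa n$.
\end{proof}

\begin{proposition}\label{Pkey}
There is a reduced divisor $B'\supset B$ on $S$ such that, for almost all $s$, every component $A\not\subset B'_s$ of $Z$ satisfies
\[
m(A)+A\cdot B<\tfrac12\,A\cdot Z.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{Laux} with $\kappa\ge4c_1\mu$, and lift $P$ to a rational section of $\Sym^b(\bigwedge^rH)^\vee$. Choose $B'\supset B$ so that $S-B'$ lies in the chosen chart, $P$ is regular there, and the vanishing in Lemma \ref{Laux} holds on all of $\Sigma$ over $S-B'$. The generic fiber of $\Theta\cap\{P=0\}$ has codimension at least two. We enlarge $B'$ so that Lemma \ref{Larc} applies to this set as well.

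There is a constant $c_2$ such that $P(\sigma)$ is a global section of $\lambda^{pb}(c_2B')$ on $S_s$. Let $A\not\subset B'_s$ be a component of $Z$. The section $\sigma$ maps $A\cap X_s$ into $\Theta_s$. So Lemma \ref{Larc} shows that $P(\sigma)$ does not vanish identically on $A$.

Let $z\notin B'_s$ be a singular point of $Z$. Then $\sigma(z)\in\Sigma_s$. By \eqref{Echain}, all derivatives of $P(\sigma)$ of order less than $T$ vanish at $z$. We may assume that $p>T$, and then $P(\sigma)$ has multiplicity at least $T$ at $z$. Intersecting its divisor with $A$ gives
\[
\#(A\cap\Sing Z)\le\frac{(pb\,\lambda+c_2B')\cdot A}{T}+A\cdot B'
\le\frac p\kappa\,\lambda\cdot A+(c_2+1)\,A\cdot B'.
\]
By \eqref{Edeg} and \eqref{Em}, there is a constant $c_3$ with
\[
m(A)+A\cdot B\le(p/4+c_3)\,\lambda\cdot A.
\]
Since $A\cdot Z=(p-1)\lambda\cdot A>0$, the result follows for $p>4c_3+2$.
\end{proof}

\subsection{Irreducibility on a surface}\label{Ssurf}

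It is convenient to separate uniqueness from existence. Consider the following assertions about a family over $X$.

\begin{description}
\item[(U)] There is a dense open $U\subset X$ with the following property for almost all $s$. The zero scheme of $\Ha$ in $U_s$ is a reduced divisor, and its preimage in any connected tame finite \'etale cover of $X_s$ has at most one irreducible component.
\item[(E)] For every dense open $U\subset X$ and almost all $s$, the section $\Ha$ has a zero in $U_s$.
\end{description}

\begin{proposition}\label{Psurf}
A prepared family satisfies {\rm (U)} and {\rm (E)}.
\end{proposition}

\begin{proof}
If $Z$ is supported on the reduction of a fixed effective divisor $B''$, then Lemma \ref{Lmult} gives $(p-1)\lambda\cdot L\le\mu B''\cdot L$. This fails for large $p$, which proves (E).

For (U), take $U=S-B'$ with $B'$ as in Proposition \ref{Pkey}. The divisor $Z\cap U_s$ is reduced by Lemma \ref{Lmult}. Let $X'\to X_s$ be a connected tame cover. By Abhyankar's lemma, the normalization of $S_s$ in $X'$ has toric singularities. A toric resolution gives a smooth projective surface $S'$ and a map $\pi:S'\to S_s$ such that $\pi^*\Omega^1(\log B_0)$ is the sheaf of logarithmic one-forms on $S'$. In particular, the vector fields $t\partial_x$ and $t\partial_y$ lift to regular vector fields on the preimage of each chart.

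Let $A'$ be a component of $\pi^*Z$ which meets $\pi^{-1}(U_s)$. It has multiplicity one, and it maps with some degree $e$ onto a component $A\not\subset B'_s$ of $Z$. Locally write $\varphi\circ\pi=\psi_1\psi_2$, where $\psi_1$ is an equation of $A'$. For a regular vector field $\xi$ on $S'$, we have $\xi(\varphi\circ\pi)=\xi(\psi_1)\psi_2$ on $A'$.

Let $\gamma'$ be a branch of $A'$, lying over a branch $\gamma$ of $A$ with ramification index $e(\gamma')$. Taking $\xi=t\partial_x$ and $\xi=t\partial_y$, we find that
\[
\ord_{\gamma'}\psi_2\le e(\gamma')\bigl(m(\gamma)+\ord_\gamma t\bigr).
\]
Sum over $\gamma'$ and apply Proposition \ref{Pkey}:
\[
A'\cdot(\pi^*Z-A')\le e\bigl(m(A)+A\cdot B\bigr)<\tfrac e2\,A\cdot Z=\tfrac12\,A'\cdot\pi^*Z.
\]
Equivalently,
\begin{equation}\label{Eself}
A'^2>A'\cdot(\pi^*Z-A').
\end{equation}

Suppose that $A''$ is a second such component. The divisor $\pi^*Z-A'-A''$ is effective and contains neither $A'$ nor $A''$. So \eqref{Eself} gives
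\[
0\le A'\cdot A''<\min(A'^2,A''^2).
\]
The intersection matrix of $A'$ and $A''$ is then positive definite. This contradicts the Hodge index theorem.
\end{proof}

\subsection{Irreducibility in general}

\begin{theorem}\label{Tmain}
Let $f:Y\to X$ be a family over $\CC$ with big monodromy and at least two moduli. There are finitely many irreducible divisors in $X$, none with big monodromy, whose complement $U$ has the following properties for almost all $s$.
\begin{enumerate}
\item[(a)] The zero scheme $Z_s$ of $\Ha$ in $U_s$ is a nonempty, reduced and irreducible divisor.
\item[(b)] The preimage of $Z_s$ in every connected tame finite \'etale cover of $X_s$ is irreducible.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (U) and (E), and then enlarge $U$.

\emph{Surfaces.} Suppose that $\dim X=2$. Let $X_1\to X$ be a connected finite \'etale cover on which an invariant lattice in $H$ has trivial monodromy modulo $3$. On $X_1$ the monodromy has determinant one. The local monodromy is quasi-unipotent and trivial modulo $3$, hence unipotent. So the family over $X_1$ is prepared, and it satisfies (U) and (E).

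Both assertions descend to $X$. Indeed, let $X'\to X_s$ be connected and tame. Any component of $X'\times_{X_s}X_{1,s}$ is a connected tame cover of $X_{1,s}$, and it surjects onto $X'$.

The open set in (U) can be defined over any given ring of definition $R$ of the family, after localizing $R$. To see this, suppose that it is defined over $R'\supset R$. After localizing $R'$, it is dense in every fiber and has the required property at every point of positive characteristic. Replace $R'$ by its image in a residue field of $R'\otimes{\rm Frac}(R)$ at a maximal ideal. This field is finite over ${\rm Frac}(R)$, so the complement of the open set has nowhere dense image in $X_R$. Remove the closure of that image.

\emph{Higher dimension.} Suppose that $n=\dim X\ge3$, and embed $X$ in a projective space over $R$. Let $\mathbb A$ be the affine space of $(n-2)$-tuples of linear forms. Let $I\subset X\times\mathbb A$ be the incidence variety. It is a vector bundle over $X$, and its fibers over $\mathbb A$ are the linear sections $X_a$.

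Choose a general $a\in\mathbb A(\CC)$ whose coordinates are algebraically independent over $R$. Then $X_a$ is a smooth irreducible surface, and the family over it has at least two moduli. It has big monodromy because $\pi_1(X_a)\to\pi_1(X)$ is surjective \cite[1.4]{deligne}. Assertion (E) for $X$ follows from (E) for such a surface, with $R$ large enough to define the given open set.

The surface $X_a$ has the model $I\to\mathbb A_R$ over $R[a]$. So there is a dense open $I^\circ\subset I$ whose fibers have the property in (U) at almost all points of $\mathbb A_R$. Let $U\subset X$ be the image of $I^\circ$. For almost all $s$, the property holds at the geometric generic point $\bar a$ of $\mathbb A_s$. In particular, $\Ha$ is not identically zero on $X_s$.

Let $X'\to X_s$ be connected and tame. By Bertini's theorem \cite[Thm.\ 6.3]{jouanolou}, $X'_{\bar a}$ is a connected tame cover of $X_{\bar a}$. Let $Z'\subset X'$ be an irreducible divisor which meets the preimage of $U_s$. Then $Z'_{\bar a}$ is a nonempty curve, and its generic points lie over the generic point of the vector bundle $I\times_XZ'$. In particular, they lie over $I^\circ$, and distinct divisors $Z'$ give curves with no common component. So $\Ha$ vanishes on at most one such $Z'$. If it vanished to order at least two on $Z'$, it would do so on $Z'_{\bar a}$, which is impossible. This proves (U).

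\emph{The exceptional divisors.} Let $V$ be an irreducible divisor in $X-U$ with big monodromy. Replace $V$ by a smooth affine open subset on which $\lambda$ and the tangent bundle are trivial. Consider the common zeros in $\Phi|_V$ of $h$ and all its iterated derivatives along $V$. This closed set is a union of leaves over $V$. Each of its fibers is therefore stable under the monodromy of $V$, and hence under $G$. The fibers lie in $\Theta$, so they are empty.

By noetherianity, finitely many of these derivatives have no common zero, and this persists for almost all $s$. By \eqref{Echain}, $\Ha$ does not vanish identically on $V_s$.

We may therefore enlarge $U$ to the complement of those divisors in $X-U$ which do not have big monodromy. The zero scheme of $\Ha$ is a Cartier divisor in a smooth variety, and it acquires no new components. Together with (U) and (E), this proves (a) and (b).
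\end{proof}

\begin{corollary}\label{Cmono}
In the situation of Theorem \ref{Tmain}, let $Z_s^\circ$ be the smooth locus of $Z_s$. For almost all $s$, the map $\pi_1(Z_s^\circ)\to\pi_1^{\rm tame}(X_s)$ is surjective. For all primes $\ell\ne p$, each of $R^wf_*\ZZ/\ell$ and $R^wf_*\ZZ_\ell$ has the same monodromy group on $Z_s^\circ$ as on $X_s$.
\end{corollary}

\begin{proof}
The first assertion restates part (b). After enlarging $R$, we may assume that $R$ is regular and that $X$ has a relative normal crossings compactification over $R$. The sheaves in question are lisse over $R[1/\ell]$, which has generic characteristic zero. Hence they are tame on $X_s$ \cite[XIII 2.3]{sga1}.
\end{proof}

\begin{remark}\label{Rsharp}
The Legendre family has big monodromy but only one modulus. The product of two Legendre families has two moduli but does not have big monodromy. In both cases the number of components grows with $p$.

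Next, take a Hodge generic surface in $\mathcal A_2$ which contains the curve of products $E_0\times E_1$, where $E_0$ is a fixed elliptic curve with complex multiplication. This curve is non-ordinary for infinitely many $p$. So one cannot always take $U=X$.
\end{remark}

\subsection{Abelian varieties and Prym varieties}\label{Sapp}

For a polarized abelian scheme and $w=1$, the Kodaira--Spencer map takes values in the space $\Sym^2E^\vee$ of symmetric forms on $E$.

\begin{lemma}\label{Lbig}
Consider a polarized abelian scheme over a smooth irreducible complex variety $V$. Let $\mathcal T\subset\Sym^2E_z^\vee$ be the image of the Kodaira--Spencer map at a point $z$. Suppose that $\mathcal T$ contains a form of rank one, and that no nontrivial decomposition $E_z=E_1\oplus E_2$ is orthogonal for all forms in $\mathcal T$. Then $V$ has big monodromy.
\end{lemma}

\begin{proof}
After passing to a finite cover, we may assume that the algebraic monodromy group is connected. Its Lie algebra $\mathfrak h$ is semisimple \cite[4.2.9]{hodge2}, so it is the annihilator of its invariant tensors. By the theorem of the fixed part, the Hodge components of an invariant tensor are flat. Hence they are killed by $\mathcal T$, viewed as a space of endomorphisms of $H_z$ of type $(-1,1)$. Thus $\mathcal T\subset\mathfrak h$. It also follows that the Hodge cocharacter acts on the algebra ${\rm End}_{\mathfrak h}(H_z)$, and so it fixes the central idempotents.

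Let $u\in\mathcal T$ have rank one, say $u=\langle a,\cdot\rangle a$. In a decomposition of $H_z$ into irreducible $\mathfrak h$-modules, $u$ is nonzero on exactly one summand $H_1$. This summand is an isotypic component. It contains $a$ and is not orthogonal to $a$, so it is nondegenerate.

The decomposition $H_z=H_1\oplus H_1^\perp$ is therefore compatible with the Hodge decomposition. It splits $E_z$ into Lagrangian subspaces of the two summands, and these are orthogonal for all forms in $\mathcal T$. So $H_1=H_z$. An irreducible semisimple subalgebra of $\mathfrak{sp}(H_z)$ which is normalized by the transvection $\exp u$ equals $\mathfrak{sp}(H_z)$ \cite[Thm.\ 1.4]{esde}.
\end{proof}

\begin{corollary}\label{Cag}
Theorem \ref{Tmain} applies to every smooth Hodge generic subvariety $X\subset\mathcal A_{g,n}$, $n\ge3$, of dimension at least two. If $X$ has codimension at most $g-3$, then $U=X$.
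\end{corollary}

\begin{proof}
The Kodaira--Spencer map is injective. The connected algebraic monodromy group is nontrivial and normal in ${\rm GSp}_{2g}$, so it is ${\rm Sp}_{2g}$.

Suppose that $X$ has codimension at most $g-3$. At a smooth point of a divisor in $X$, the space $\mathcal T$ has codimension at most $g-2$. The forms of rank one make up a projective variety of dimension $g-1$, so $\mathcal T$ contains one of them. The forms for which a given nontrivial decomposition is orthogonal have codimension at least $g-1$. By Lemma \ref{Lbig}, every divisor in $X$ has big monodromy.
\end{proof}

\begin{corollary}\label{Cprym}
Let $g\ge4$. For all but finitely many $p$, the covers with non-ordinary Prym variety form a reduced and irreducible divisor in $\mathcal R_g\otimes\overline{\mathbb F}_p$.
\end{corollary}

\begin{proof}
Let $X$ be the moduli space of curves of genus $g$ with symplectic level $6$ structure. Over $\ZZ[1/6,\zeta_3]$ it is a finite \'etale cover of $\mathcal R_g$, and it carries the family of Prym varieties. At a point $(C,\eta)$ we have $E=H^0(C,\omega_C\otimes\eta)$. The Kodaira--Spencer map is dual to the multiplication map $\Sym^2E\to H^0(C,\omega_C^2)$ \cite[7.5]{beauville}. Its rank is at least $\dim E=g-1\ge3$.

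Let $V\subset X$ be an irreducible divisor, and let $(C,\eta)$ be a general point of $V$. The tangent space to $V$ is the annihilator of a nonzero $q\in H^0(C,\omega_C^2)$. The hyperelliptic locus has codimension $g-2\ge2$, so $C$ is not hyperelliptic. Hence $\omega_C\otimes\eta$ has no base points. Evaluation at a zero of $q$ is then a tangent vector to $V$ of rank one.

Suppose that a nontrivial decomposition $E=E_1\oplus E_2$ is orthogonal for all tangent vectors to $V$. Then $E_1\cdot E_2\subset\CC q$. Multiplication by a nonzero section is injective, so $\dim E_1=\dim E_2=1$. This contradicts $\dim E\ge3$.

By Lemma \ref{Lbig}, every divisor in $X$ has big monodromy, and therefore so does $X$. Theorem \ref{Tmain} applies with $U=X$, and its conclusion descends to $\mathcal R_g$.
\end{proof}

\end{document}
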